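\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\vp}{\varepsilon}
\newcommand{\ovl}{\overline}
\newcommand{\db}{\bar\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Dom}{\operatorname{Dom}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{\bf{Remark}}

\begin{document}

\begin{center}
{\bf
PINCHED STEIN NEIGHBORHOODS,\\ THE DIEDERICH--FORN\AE SS INDEX, AND\\
REGULARITY OF THE $\pmb{\bar\partial}$-NEUMANN PROBLEM}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.25in}

\centerline{1. INTRODUCTION}

Our aim is to find out how much Sobolev regularity in the $\db$-Neumann problem
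is forced by good pseudoconvex neighborhoods. Throughout, $\Omega$ is a bounded
pseudoconvex domain in $\C^n$, $n\ge2$, with $C^\infty$ boundary, and
$\Omega_\vp=\{z:\dist(z,\ovl\Omega)<\vp\}$. For $0<r<1$, we say that
$\ovl\Omega$ has {\em $r$-pinched neighborhoods\/} if there are arbitrarily
small $\vp>0$ and pseudoconvex domains $\widetilde\Omega_\vp$, not necessarily
smooth, such that
\begin{equation}\label{pinch}
\Omega_{r\vp}\subseteq\widetilde\Omega_\vp\subseteq\Omega_\vp .
\end{equation}
Straube ([\ref{S1}]) obtained estimates in all Sobolev spaces when
(\ref{pinch}) holds for all small $\vp$ with $r=r(\vp)=1-o(\vp^2)$. We show in
section~2 (Theorem~\ref{thm1}) that no rate is needed: it suffices that $r\to1$
along one sequence $\vp\to0$. In fact, a fixed ratio $r$ gives estimates in
$W^s$ for $s<\sqrt{r/(1-r)}$, while for each $s>\sqrt{1/(1-r)}$ they can fail.

The proof goes through a condition on the null space of the Levi form, which
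is shown to imply Sobolev estimates in section~3 (Theorem~\ref{thm2}). The same
condition yields estimates in terms of the Diederich--Forn\ae ss index and the
Steinness index (Theorem~\ref{thm3}). In particular, {\em if either index equals
one, the $\db$-Neumann problem is globally regular, in every dimension and at
every form level}. For the Diederich--Forn\ae ss index, this was known under
additional hypotheses. Kohn ([\ref{K3}]), Harrington ([\ref{Ha}]), and Pinton
and Zampieri ([\ref{PZ}]) require control of the defining functions as the
exponent tends to one. Liu and Straube ([\ref{LS}]), whose result is the closest
to ours, require comparable sums of Levi eigenvalues, which covers domains in
$\C^2$. With no additional hypothesis, Berndtsson and Charpentier ([\ref{BC}])
reach all $s$ below half the index, and so only $s<1/2$.

Section~4 contains the examples. There we also prove that on the worm domains,
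Sobolev estimates hold all the way up to the exponent at which Barrett
([\ref{B1}]) showed that they fail (Theorem~\ref{thm4}).

We write $N_q$ and $P_q$ for the $\db$-Neumann operator and the Bergman
projection on $(0,q)$-forms. We call $\Omega$ {\em regular in $W^s$\/} if $N_q$,
$1\le q\le n$, and $P_q$, $0\le q\le n$, are continuous on the $L^2$-Sobolev
spaces $W^s_{(0,q)}(\Omega)$. The standard facts that we use can be found in
[\ref{S2}].
\bigskip
\goodbreak

\centerline{2. DOMAINS WITH PINCHED STEIN NEIGHBORHOODS}

Put $s(r)=\sqrt{r/(1-r)}$ for $1/2\le r<1$, and $s(r)=1/(2-2r)$ for
$0<r\le1/2$. In both cases, $s(r)\ge\sqrt{r/(1-r)}$.

\begin{thm}\label{thm1}
Let $0<r<1$.

{\rm(a)} If $\ovl\Omega$ has $r$-pinched neighborhoods, then $\Omega$ is regular
in $W^s$ for $0\le s<s(r)$. In particular, if {\rm(\ref{pinch})} holds for
sequences $\vp_j\to0$ and $r_j\to1$, then $\Omega$ is regular in $W^s$ for all
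$s\ge0$.

{\rm(b)} For every $s>1/\sqrt{1-r}$, there is a smooth bounded pseudoconvex
domain in $\C^2$ whose closure has $r$-pinched neighborhoods and on which $P_0$
is not continuous in $W^s$.
\end{thm}

\begin{rem}
On the domains in (b), $N_1$ cannot be continuous in all Sobolev spaces
([\ref{BS}]). So the condition $r_j\to1$ cannot be replaced by any fixed ratio.
We do not determine the exact threshold for a fixed $r$, but the bounds in (a)
and (b) differ by less than $\sqrt{1-r}$.
\end{rem}

\begin{rem}
Having $r$-pinched neighborhoods for some $r>0$ is uniform $H$-convexity. By
(a), this property alone implies regularity in $W^s$ for some $s>1/2$.
\end{rem}

Part (b) is proved in section~4. For part (a) we need some notation. Let
$\delta$ be a smooth defining function that equals the signed boundary distance
near $b\Omega$, and let $\nu$ be the outward unit normal. Subscripts on
functions denote derivatives. We write
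$\cL_g(v,\bar v')=\sum g_{j\bar k}v_j\bar v'_k$ and $\cL_g(v)=\cL_g(v,\bar v)$.
Near $b\Omega$, the field $L=4\sum\delta_{\bar j}\,\partial/\partial z_j$
satisfies $L\delta=1$, and $(L+\bar L)/2$ is the normal derivative. Both $L$ and
$\partial\delta$ are constant along normal lines. Let $\cN$ be the compact set
of pairs $(p,v)$, where $p\in b\Omega$ and $v$ is a unit vector in the null
space of the Levi form at $p$. Define $(1,0)$-forms by
\[
\omega(v)=\cL_\delta(v-\partial\delta(v)L,\bar L),\qquad
\omega_\rho=\omega+\partial h\quad\text{if }\rho=e^h\delta .
\]
On complex tangent vectors, $\omega_\rho$ is the $(1,0)$-part of the D'Angelo
form of the defining function $\rho$. The forms $\omega_\rho$ make up a convex
set. Let $\cA$ be the real vector space of forms $a\omega+\partial h$, with
$a\in\mathbb R$ and $h\in C^\infty(\ovl\Omega)$ real. For
$\theta=\sum\theta_jdz_j$, put
\[
\Theta_\theta(v)=-\re\sum_{j,k}\frac{\partial\theta_j}{\partial\bar z_k}
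v_j\bar v_k ,
\]
so that $\Theta_{\partial h}=-\cL_h$. In formulas on $\cN$ we usually omit the
argument $v$; thus $|\theta|$ stands there for $|\theta(v)|$.

We say that $\Omega$ satisfies {\em condition $H(s)$\/} if for every $\mu>0$
there are $\theta\in\cA$ and a smooth defining function $\rho$ with
\begin{equation}\label{H}
\Theta_\theta\ge|\theta|^2+s^2|\omega_\rho|^2-\mu\qquad\text{on }\cN .
\end{equation}
Nothing is assumed about how $\theta$ and $\rho$ depend on $\mu$. By
Theorem~\ref{thm2} below, part (a) follows once we verify $H(s)$ for $s<s(r)$.

We begin with some computations that are essentially known ([\ref{L1}],
[\ref{Sa}], [\ref{Y2}]). If $(p,v)\in\cN$, then
$\sum_j\delta_{j\bar k}v_j=\omega(v)\delta_{\bar k}$. Also, $\omega$ differs
from $4\sum\delta_{j\bar k}\delta_k\,dz_j$ by a multiple of $\partial\delta$,
which does not contribute to $\Theta_\omega(v)$. Differentiating this
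expression, we find
\begin{equation}\label{der}
\frac d{dt}\cL_\delta(p+t\nu)(v)\Big|_{t=0}=-\Theta_\omega(v)-|\omega(v)|^2 .
\end{equation}
Now let $\rho=e^h\delta$, $b\in\C$, and $v_t=v+t(b-\partial h(v))L$. By
(\ref{der}) and the product rule, we have at the point $p+t\nu$
\begin{equation}\label{exp}
\begin{split}
e^{-h}\partial\rho(v_t)&=tb+O(t^2),\\
e^{-h}\cL_\rho(v_t)&=t\big(-\Theta_{\omega_\rho}(v)-|\omega_\rho(v)|^2
+2\re\bar b\,\omega_\rho(v)\big)+O(t^2).
\end{split}
\end{equation}
Suppose that $\cL_\rho+(\eta-1)|\partial\rho|^2/\rho$ is positive semidefinite
near $b\Omega$, inside $\Omega$ if $0\le\eta<1$ and outside $\ovl\Omega$ if
$\eta>1$. The choice $b=\omega_\rho(v)/(1-\eta)$ in (\ref{exp}) then gives
\begin{equation}\label{eta}
(1-\eta)\Theta_{\omega_\rho}\ge\eta|\omega_\rho|^2\qquad\text{on }\cN .
\end{equation}
By Oka's lemma we may take $\rho=\delta$ and $\eta=0$. Hence (compare
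[\ref{L2}])
\begin{equation}\label{oka}
\Theta_\omega\ge0\qquad\text{on }\cN .
\end{equation}

The main step is to turn one rough neighborhood into a smooth function. We use
an infimal convolution, as in the theory of viscosity solutions ([\ref{CIL}]),
with a logarithmic penalty.

\begin{lem}\label{lem1}
Let $\ovl\Omega$ have $r$-pinched neighborhoods. There is a constant $C$ such
that for every small $\mu>0$ there is $\ell\in C^\infty(\C^n)$ with
$\ell\ge\log r$ everywhere, $\ell\le2\mu$ on $b\Omega$, and
\begin{equation}\label{ell}
\cL_\ell+\Theta_\omega+(1-C\mu)|\partial\ell-\omega|^2\le C\mu
\qquad\text{on }\cN .
\end{equation}
\end{lem}

\begin{proof}
Take $\vp$ as in (\ref{pinch}), small depending on $\mu$. Constants $C$ will
depend on neither $\mu$ nor $\vp$. The function
$\psi(\zeta)=\mu\log(1+|\zeta|^2/\vp^2)$ satisfies
\begin{equation}\label{psi}
(\vp+|\zeta|)|\nabla\psi(\zeta)|+(\vp+|\zeta|)^2|\nabla^2\psi(\zeta)|\le C\mu .
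\end{equation}
Therefore
\[
\ell_0(z)=\min_{y\notin\widetilde\Omega_\vp}
\Big(\log\frac{\dist(y,\ovl\Omega)}{\vp}+\psi(y-z)\Big)
\]
is Lipschitz and semiconcave. Clearly $\ell_0\ge\log r$. If
$\dist(z,b\Omega)\le\vp$, there is a point of $b\Omega_\vp$ within $2\vp$ of
$z$, so $\ell_0(z)\le2\mu$. For such $z$, every minimizer $y$ satisfies
$r\vp\le\delta(y)\le2\vp$ and $|y-z|\le C_\mu\vp$.

Fix $(p,v)\in\cN$. Let $z$, $|z-p|<\vp$, be a point where $\ell_0$ has a second
order Taylor expansion; almost every point qualifies, by Alexandrov's theorem.
Let $y$ be a minimizer, and put $t=\delta(y)$, $m=\vp+|y-z|$, and
$\xi=\partial\ell_0(z)$. Near $(z,y)$, the function
\[
G(z',y')=\log(\delta(y')/\vp)+\psi(y'-z')-\ell_0(z')
\]
is nonnegative when $y'\notin\widetilde\Omega_\vp$, and $G(z,y)=0$. In
particular $\xi=-\partial\psi(y-z)$, so that $|\xi|\le C\mu/m$. At $(z,y)$ we
have $\partial G(v,v')=\partial\delta(y)(v')/t-\xi(v')$, and so $\partial G\ne0$.

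The set $\{G<0\}$ lies in the pseudoconvex domain
$\C^n\times\widetilde\Omega_\vp$, while $(z,y)$ does not. Hence $\cL_G\ge0$ on
the kernel of $\partial G$ at $(z,y)$. Indeed, otherwise the usual proof of
Levi's condition, which needs only the Taylor expansion, gives analytic discs in
$\{G<0\}$ converging to a disc through $(z,y)$ with boundary in $\{G<0\}$. This
contradicts the continuity principle. Thus
\begin{equation}\label{levi}
\cL_{\ell_0}(z)(v)\le\frac1t\cL_\delta(y)(v')-|\xi(v')|^2+\cL_\psi(y-z)(v'-v)
\end{equation}
whenever $\partial\delta(y)(v')=t\xi(v')$. This condition holds, with
$\xi(v')=b$, for
\[
v'=v_0+tbL(y),\qquad v_0=v-\partial\delta(y)(v)L(y),\qquad
b=\frac{\xi(v_0)}{1-t\xi(L(y))}.
\]
Since $|v_0-v|\le Cm$ and $t\le2m$, we have $|b-\xi(v)|\le C\mu(1+|\xi(v)|)$ and
$|v'-v|\le Cm(1+|b|)$. By (\ref{psi}), the last term in (\ref{levi}) is at most
$C\mu(1+|b|^2)$.

Let $p'$ be the boundary point nearest to $y$. The vector $v_0$ depends only on
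$p'$, and $\cL_\delta(p')(v_0)$ is a smooth nonnegative function of
$p'\in b\Omega$ that vanishes at $p$. So it is $O(m^2)$. Expanding along the
normal at $p'$ and using (\ref{der}), we get
\[
\frac1t\cL_\delta(y)(v')=-\Theta_\omega(v)-|\omega(v)|^2+2\re\bar b\,\omega(v)
+O\Big(\frac{m^2}t+m\Big)(1+|b|^2),
\]
where $\omega$ and $\Theta_\omega$ are evaluated at $p$. For small $\vp$ the
error is at most $\mu(1+|b|^2)$, uniformly in $(p,v)$. Now (\ref{levi}) becomes
\[
\cL_{\ell_0}(z)(v)+\Theta_\omega(v)
+(1-C\mu)|\partial\ell_0(z)(v)-\omega(v)|^2\le C\mu
\]
for almost all $z$ with $|z-p|<\vp$. The singular part of the Hessian of a
semiconcave function is nonpositive, so the inequality holds in the sense of
distributions. Its coefficients are constant in $z$. Let $\ell$ be the
convolution of $\ell_0$ with a nonnegative mollifier supported in
$\{|\zeta|<\vp\}$. Jensen's inequality gives (\ref{ell}) at $(p,v)$.
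\end{proof}

We can now verify $H(s)$. Put $\kappa=1-C\mu$ and $f=e^{\kappa\ell}$, so that
$f\ge r$, and $f\le e^{2\mu}$ on $b\Omega$. For $g>0$, let
$\theta_g=\partial\log g-\kappa\omega$. The expression
\[
\mathcal E(g):=g\big(\Theta_{\theta_g}-|\theta_g|^2\big)
=-\cL_g+2\kappa\re(\bar\omega\,\partial g)
-\big(\kappa\Theta_\omega+\kappa^2|\omega|^2\big)g
\]
is linear in $g$. On $\cN$, (\ref{ell}) gives $\mathcal E(f)\ge-2C\mu$, and
(\ref{oka}) gives $\mathcal E(1)\le-\kappa^2|\omega|^2$. Fix $0<r'<r$, and take
$g=f-r'$ and $\theta=\theta_g$. Then
$\mathcal E(g)\ge r'\kappa^2|\omega|^2-2C\mu$. Dividing by $g$, we obtain
\begin{equation}\label{sub}
\Theta_\theta-|\theta|^2\ge\lambda|\omega|^2-C'\mu,\qquad
\lambda=\frac{r'}{1-r'},
\end{equation}
with $C'$ independent of $\mu$. This is $H(\sqrt\lambda)$.

If $r\le1/2$, put $a=(1+\lambda)/2=1/(2-2r')<1$. Note that
$\theta=-\kappa\omega_\rho$ with $\rho=g^{-1/\kappa}\delta$. By (\ref{sub}) and
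convexity,
\[
\Theta_{a\theta}-|a\theta|^2
\ge a\kappa^2\big(\lambda|\omega|^2+(1-a)|\omega_\rho|^2\big)-C'\mu
\ge a^2\kappa^2|\omega_{\rho'}|^2-C'\mu,
\]
where $\omega_{\rho'}=(\lambda\omega+(1-a)\omega_\rho)/a$. So $H(s)$ holds for
$s<a$. Letting $r'\to r$, we obtain $H(s)$ for all $s<s(r)$ in both cases. This
reduces Theorem~\ref{thm1}(a) to Theorem~\ref{thm2}.
\bigskip
\goodbreak

\centerline{3. A GENERAL SUFFICIENT CONDITION}

\begin{thm}\label{thm2}
If $\Omega$ satisfies $H(s_0)$, then $\Omega$ is regular in $W^s$ for
$0\le s<s_0$.
\end{thm}

Before the proof, we give a second application. The Diederich--Forn\ae ss index
$DF$ is the supremum of the $\eta\in(0,1)$ such that $-(-\rho)^\eta$ is
plurisubharmonic in $\Omega$ near $b\Omega$ for some smooth defining function
$\rho$. It is positive ([\ref{DF2}]). The Steinness index $S$ ([\ref{Y1}]) is
the infimum of the $\eta>1$ such that $\rho^\eta$ is plurisubharmonic outside
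$\ovl\Omega$ near $b\Omega$ for some such $\rho$. If there is no such $\eta$, we
read $S/(S-1)$ as $0$.

\begin{thm}\label{thm3}
Every smooth bounded pseudoconvex domain in $\C^n$ is regular in $W^s$ for
\begin{equation}\label{range}
0\le s<\frac12\Big(\frac{DF}{1-DF}+\frac S{S-1}\Big).
\end{equation}
In particular, it is regular in $W^s$ for all $s\ge0$ if $DF=1$ or $S=1$.
\end{thm}

Indeed, let $(\rho_1,\eta_1)$ and $(\rho_2,\eta_2)$ be admissible in the two
definitions. By (\ref{eta}), the forms
$\gamma_i=\frac{\eta_i}{1-\eta_i}\omega_{\rho_i}$ satisfy
$\Theta_{\gamma_i}\ge|\gamma_i|^2$ on $\cN$. So for
$\theta=(\gamma_1+\gamma_2)/2$ we have
$\Theta_\theta\ge|\theta|^2+|(\gamma_1-\gamma_2)/2|^2$. Moreover,
$(\gamma_1-\gamma_2)/2=s_0\omega_\rho$ for some $\rho$, where
$2s_0=\frac{\eta_1}{1-\eta_1}+\frac{\eta_2}{\eta_2-1}$. Thus $H(s_0)$ holds. If
there is no admissible $\eta_2$, use $\gamma_2=0$. Hence Theorem~\ref{thm3}
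follows from Theorem~\ref{thm2}.

\begin{rem}
As in [\ref{BC}], we compare the Bergman projection with a weighted one, for a
weight whose gradient is bounded by its own Hessian. Our weights are operators:
powers of a tangential derivative take the place of powers of a defining
function, a correspondence that appears in [\ref{K3}] and [\ref{PZ}]. They are
truncated as in Agmon's proofs of exponential decay ([\ref{A}]), so that no a
priori regularity is needed. The argument requires bounds only for contractions
with D'Angelo forms. Wedge products with them, which are estimated in
[\ref{LS}] with the help of comparable eigenvalues, never have to be small.
\end{rem}

The proof of Theorem~\ref{thm2} takes up the rest of this section.

\smallskip\noindent{\em Preliminaries.} Fix $0<s<s_0$. For small $c>0$, the
form $\theta_*=-c\,\partial|z|^2$ satisfies
$\Theta_{\theta_*}-|\theta_*|^2\ge c/2$ on $\cN$. The expression
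$\Theta_\theta-|\theta|^2$ is concave in $\theta$. Take $\mu$ small in $H(s_0)$,
and replace $\theta$ by $(s/s_0)^2\theta+(1-(s/s_0)^2)\theta_*$. With
$\beta=-s\omega_\rho$, we then have $\Theta_\theta>|\theta|^2+|\beta|^2$ on
$\cN$. From now on $\theta$ and $\beta$ are fixed, and constants may depend on
them.

Let $Y_k=\partial/\partial z_k-\delta_kL$. Let $e_i$ run through the
$(1,0)$-forms $\delta\,dz_k$, $\partial\delta$, and
$\cL_\delta(\cdot,\bar Y_k)$. Their common zeros among the unit vectors over
$\ovl\Omega$ form exactly $\cN$. By compactness, there are $c,C>0$ such that on
$\ovl\Omega\times\C^n$
\begin{equation}\label{pt}
\Theta_\theta(v)\ge|\theta(v)|^2+|\beta(v)|^2+c|v|^2-C\sum_i|e_i(v)|^2 .
\end{equation}

Let $\cD=\Dom\db\cap\Dom\db^*$, with the graph norm $\|\cdot\|_\cD$. Forms
smooth on $\ovl\Omega$ are dense in $\cD$, so estimates need only be checked for
them. For a form $V$, let $V_K$ be the vector $(V_{jK})_{j=1}^n$. The adjoint
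$\iota_\gamma$ of $\bar\gamma\wedge$ is given by
$(\iota_\gamma V)_K=\gamma(V_K)$. The Kohn--Morrey formula reads
\begin{equation}\label{KM}
\|\db V\|^2+\|\db^*V\|^2=\sum_j\Big\|\frac{\partial V}{\partial\bar z_j}\Big\|^2
+{\sum_K}'\int_{b\Omega}\cL_\delta(V_K).
\end{equation}
In positive degree, the left-hand side dominates $\|V\|_\cD^2$. We also have the
standard estimate
\begin{equation}\label{mult}
\|\delta V\|_1+\sum_i\|\iota_{e_i}V\|_{1/2}\le C\|V\|_\cD .
\end{equation}
To see it, let $g$ be a coefficient of one of the forms on the left. Then
(\ref{KM}) controls $\|\db g\|$, hence $\|\Delta g\|_{-1}$. It also controls
$\|g\|_{L^2(b\Omega)}$, by the Cauchy--Schwarz inequality for the Levi form, and
$\delta V$ vanishes on $b\Omega$. Now apply the estimates for the Dirichlet
problem.

\smallskip\noindent{\em A tangential operator.} Identify a collar in $\Omega$
with $b\Omega\times(-t_0,0)$ through $(p,t)\mapsto p+t\nu(p)$. We multiply forms
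by the square root of the Jacobian, so that the measure becomes the product
measure. The form $\db\delta$ is independent of $t$ and has constant length.
Choose a metric connection $\nabla$ on the bundle of $(0,1)$-covectors of $\C^n$
over $b\Omega$ for which $\db\delta$ is parallel, and extend it to the exterior
algebra. Put $\Lambda=(1+\nabla^*\nabla)^{1/2}$. This is a self-adjoint elliptic
pseudodifferential operator of order one on $b\Omega$ with scalar principal
symbol. It preserves degrees and commutes with $\db\delta\wedge$. We let it act
on each slice $t=\text{const}$.

Let $T=\frac i2(L-\bar L)$. Since
$\partial/\partial\bar z_k=\bar Y_k+\delta_{\bar k}(\partial_t+iT)$, we have
\[
\db=\db\delta\wedge\partial_t+D_t,\qquad
D_t=\sum_kd\bar z_k\wedge\nabla_{\bar Y_k}+i\,\db\delta\wedge\nabla_T
+(\text{order }0).
\]
Also $\Lambda^2=1+\nabla_T^*\nabla_T+\sum\nabla_{X_j}^*\nabla_{X_j}$, where $T$
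is taken at $t=0$ and the $X_j$ are the projections of the real coordinate
fields to the complex tangent spaces of $b\Omega$. Applying $\bar Y_k$ to
$L\delta=1$ gives
$\partial\delta([\bar Y_k,T])=-\ovl{\omega(Y_k)}\,\partial\delta(T)$. That is,
$[\bar Y_k,T]=-\ovl{\omega(Y_k)}\,T$ modulo the $X_j$. As $\db\delta$ is
parallel, it follows that $[D_0,\nabla_T]=-\bar\omega\wedge\nabla_T$, modulo
terms of order zero and matrix multiples of the $\nabla_{X_j}$. Consequently
\begin{equation}\label{G}
G_t:=\tfrac12\Lambda^{-2}[D_t,\Lambda^2]=-\bar\omega\wedge{}+K,\qquad
K=\sum_jE_j\nabla_{X_j}+E_0+tE',
\end{equation}
where $E_j$ and $E_0$ have order $-1$ and $E'$ has order $0$, all smooth in $t$.
The adjoint $K^*$ has the same form.

If $Y$ is a tangential field of type $(1,0)$ on $b\Omega$, then
$\nabla_Y^*\Lambda^{-1}\nabla_Y$ and
$\nabla_{\bar Y}^*\Lambda^{-1}\nabla_{\bar Y}$ have the same principal symbol, of
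order one. Hence
$\|\Lambda^{-1/2}\nabla_YV\|\le C(\|\nabla_{\bar Y}V\|+\|V\|)$. In the collar,
$\bar Y$ differs from a field of type $(0,1)$ by $t$ times a smooth field. So
(\ref{KM}) and (\ref{mult}) give, with norms over the collar,
\begin{equation}\label{K}
\|t\Lambda V\|+\|\Lambda^{1/2}KV\|+\|\Lambda^{1/2}K^*V\|\le C\|V\|_\cD .
\end{equation}

To commute functions of $\Lambda$ with other operators, we use matrices with
respect to an orthonormal eigenbasis of $\Lambda$, with eigenvalues
$\lambda_i\ge1$.

\begin{lem}\label{lem2}
Let $G$ be a pseudodifferential operator of order zero on $b\Omega$. Suppose
$|\partial^\alpha k(x,y)|\le\epsilon(1+|x-y|)^m$ for $x,y\ge1$ and
$|\alpha|\le2$. Then $k(\lambda_i,\lambda_j)G_{ij}$ is the matrix of an operator
of norm at most $C\epsilon$, where $C$ depends only on $m$ and on finitely many
seminorms of $G$.
\end{lem}

\begin{proof}
The iterated commutators of $G$ with $\Lambda$ are bounded. So for every $l$,
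$(1+(\lambda_i-\lambda_j)^2)^lG_{ij}$ is the matrix of a bounded operator.
Dividing $k$ by $(1+(x-y)^2)^l$, we reduce to the case where $m=-2$ and $G$ is
merely bounded. On a square $[a,a+1)\times[b,b+1)$ with integer corners, the
fundamental theorem of calculus writes $k$ as a superposition of products of
indicator functions of intervals, of total mass at most
$C\epsilon(1+|a-b|)^{-2}$. The corresponding block therefore has norm at most
$C\epsilon(1+|a-b|)^{-2}\|G\|$. Now sum over the diagonals
$a-b=\text{const}$.
\end{proof}

Suppose that $g(x)=0$ for $x\le R$ and that $|g^{(l)}(x)|\le Cx^{-l}$ for
$l=1,2,3$. Then, in operator norm and uniformly in $t$,
\begin{align}
e^{g(\Lambda)}D_te^{-g(\Lambda)}-D_t&=-\Lambda g'(\Lambda)G_t+O(1/R),
\label{c1}\\
[g(\Lambda),D_t]&=-\Lambda g'(\Lambda)G_t+O(1/R),\label{c2}\\
[g(\Lambda),G]&=O(1/R)\qquad\text{for $G$ of order zero}.\label{c3}
\end{align}
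Indeed, the left-hand side of (\ref{c1}) has the matrix
$k(\lambda_i,\lambda_j)(G_t)_{ij}$, where
\[
k(x,y)=2x^2\,\frac{e^{g(x)-g(y)}-1}{y^2-x^2},\qquad k(x,x)=-xg'(x).
\]
The function $k(x,y)-k(x,x)$ vanishes unless $\max(x,y)\ge R$. Where
$|x-y|\le x/2$, we have $|\partial^\alpha k|\le Cx^{-|\alpha|}$ for
$|\alpha|\le2$. Elsewhere $\max(x,y)\le3|x-y|$, and these derivatives grow at
most polynomially. So Lemma~\ref{lem2} applies to $k(x,y)-k(x,x)$ with
$\epsilon=C/R$. For (\ref{c2}), replace the numerator by $g(x)-g(y)$. For
(\ref{c3}), take $k=g(x)-g(y)$.

\smallskip\noindent{\em The weights.} Let $\zeta$ be smooth and nondecreasing,
equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large $R$ and for
$R'\ge R^2$, put
\[
b(x)=\zeta\Big(\frac{\log x}{\log R}\Big)-\zeta\Big(\frac{\log x}{\log R'}\Big),
\qquad\phi(x)=\int_1^xb(y)^2\,\frac{dy}y .
\]
Then $0\le b\le1$, $b$ is supported in $[R,R'^2]$, $b=1$ on $[R^2,R']$, and
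$|x^lb^{(l)}(x)|\le C_l/\log R$ for $l\ge1$. Let $0\le\chi(t)\le1$ be a cutoff
function that is $1$ near $0$ and $0$ near $-t_0$. Define
\[
B=\chi(t)b(\Lambda),\qquad\Phi=\chi(t)^2\phi(\Lambda),
\]
extended by zero off the collar. These operators are bounded and self-adjoint
on $L^2$, and $0\le B\le1$. For $\gamma=a\omega+\partial h\in\cA$, which we now
identify with the pair $(a,h)$, set
\[
A_\gamma=e^{BhB}e^{-a\Phi},\qquad d_\gamma=A_\gamma\db A_\gamma^{-1}.
\]
Note that
\begin{equation}\label{dual}
(A_\gamma f,A_{-\gamma}g)=(f,g).
\end{equation}
On each slice, $B$ and $e^{a\Phi}$ differ from scalars by smoothing operators of
finite rank. They preserve smoothness on $\ovl\Omega$ and have bounded
commutators with $\db$. So they preserve $\Dom\db$ and, being self-adjoint, also
$\Dom\db^*$. The same then holds for $BhB$ and its exponential. Thus for fixed
$R$ and $R'$, $d_\gamma$ is a bounded perturbation of $\db$.

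Below, $o(1)$ refers to $R\to\infty$. It is uniform in $R'$, and in $\gamma$ on
the two segments from $\theta$ to $\pm\beta$. Call a family $Z$ of bounded
operators {\em negligible\/} if
\[
\|ZV\|+\|Z^*V\|\le o(1)\|V\|_\cD,\qquad V\in\cD,
\]
and write $\equiv$ for equality modulo negligible families. By (\ref{c3}), the
commutator of $B$ with $K$, with $K^*$, or with a smooth matrix function has
norm $O(1/R)$. We use this without further mention.

\begin{lem}\label{lem3}
$[\db,B]\equiv0$ and $d_\gamma\equiv\db-\bar\gamma\wedge B^2$.
\end{lem}

\begin{proof}
We have $[\db,B]=\chi'b(\Lambda)\,\db\delta\wedge{}+\chi[D_t,b(\Lambda)]$. The
second term has norm $O(1/\log R)$, by (\ref{c2}). The first is uniformly
bounded. It is negligible by (\ref{K}), because $b(x)\le x/R$ and $\chi'=0$ near
$t=0$. It follows also that $B$, $M:=BhB$, and $e^{uM}$, $|u|\le1$, are
uniformly bounded on both $L^2$ and $\cD$. Multiplication by these self-adjoint
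operators, on either side, therefore preserves negligibility.

Next, (\ref{c1}) with $g=-a\chi^2\phi$, together with (\ref{G}), gives
\[
e^{-a\Phi}\db e^{a\Phi}=\db+a(\chi^2)'\phi(\Lambda)\,\db\delta\wedge{}
-aB^2\bar\omega\wedge{}+aB^2K+O(1/R).
\]
The second and fourth terms are negligible by (\ref{K}), since
$\phi(x)\le x(\log R)/R$ and $b(x)^2\le(x/R)^{1/2}$. Finally,
$[\db,M]\equiv\db h\wedge B^2$, and
\[
e^M\db e^{-M}=\db-\int_0^1e^{uM}[\db,M]e^{-uM}\,du .
\]
Up to errors of norm $O(1/R)$, $e^{uM}$ commutes with $\db h\wedge B^2$ and with
$\bar\omega\wedge B^2$. The lemma follows.
\end{proof}

\noindent{\em The basic estimate.} Write $d=d_\theta$ and
$Q(V)=\|dV\|^2+\|d^*V\|^2$. We claim that there is $\kappa_0<1$ such that for
large $R$, all $R'\ge R^2$, and all $V\in\cD$ of positive degree,
\begin{equation}\label{basic}
\|V\|_\cD^2\le CQ(V),\qquad
2\|\iota_\theta B^2V\|^2+2\|\iota_\beta B^2V\|^2\le\kappa_0\,Q(V).
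\end{equation}
In the following computation we drop errors of size $o(1)\|V\|_\cD^2$. By
Lemma~\ref{lem3},
\[
Q(V)=\|\db V-\bar\theta\wedge B^2V\|^2+\|\db^*V-\iota_\theta B^2V\|^2 .
\]
By the same lemma,
$(\db^*V,\iota_\theta B^2V)=(\db^*B^2V,\iota_\theta V)=(B^2V,\db\iota_\theta V)$.
Hence
\[
Q(V)=\|\db V\|^2+\|\db^*V\|^2+\sum_j\|\bar\theta_jB^2V\|^2
-2\re\big((\iota_\theta\db+\db\iota_\theta)V,B^2V\big).
\]
Now
\[
\iota_\theta\db+\db\iota_\theta=\sum_j\theta_j\frac\partial{\partial\bar z_j}
+\sum_{j,k}\frac{\partial\theta_j}{\partial\bar z_k}\,
d\bar z_k\wedge\iota_{dz_j}.
\]
Together with (\ref{KM}), this yields
\[
Q(V)\ge\sum_j\Big\|\frac{\partial V}{\partial\bar z_j}-\bar\theta_jB^2V\Big\|^2
+2{\sum_K}'\int_\Omega\Theta_\theta\big((BV)_K\big).
\]
Insert (\ref{pt}). By (\ref{mult}), $\|\iota_{e_i}BV\|\le CR^{-1/2}\|V\|_\cD$.
Using $\|B\|\le1$ and restoring the errors, we arrive at
\begin{equation}\label{pre}
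Q(V)\ge2\|\iota_\theta B^2V\|^2+2\|\iota_\beta B^2V\|^2+2c\|B^2V\|^2
-o(1)\|V\|_\cD^2 .
\end{equation}
On the other hand, Lemma~\ref{lem3} shows that
$\|V\|_\cD^2\le C(Q(V)+\|B^2V\|^2)$ for large $R$. With (\ref{pre}), this gives
the first inequality in (\ref{basic}). The second follows, because the term
$2c\|B^2V\|^2$ in (\ref{pre}) is at least a fixed positive multiple of the two
terms before it.

\smallskip\noindent{\em The Bergman projections.} Fix $0\le q<n$ (note that
$P_n$ is the identity). Let $\cK_\gamma=A_\gamma(\ker\db)$ be the kernel of
$d_\gamma$ on $(0,q)$-forms, and let $\Pi$ be the orthogonal projection onto
$\cK_\theta$. Fix $\kappa_1\in(\kappa_0,1)$. Let $\gamma_\pm$ lie on the segment
from $\theta$ to $\pm\beta$, and let $F_\pm\in\cK_{\gamma_\pm}$. We claim that
for large $R$,
\begin{equation}\label{angle}
\|(I-\Pi)(F_++F_-)\|^2\le\kappa_1\big(\|F_+\|^2+\|F_-\|^2\big).
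\end{equation}
Put $U=(I-\Pi)(F_++F_-)$. Being similar to $\db$, the operator $d$ has closed
range and $d^2=0$. So $U=d^*V$ for a $(0,q+1)$-form $V$ with $dV=0$. Then
$V\in\cD$ and $Q(V)=\|U\|^2$. Since $(F_\pm,d^*_{\gamma_\pm}V)=0$,
Lemma~\ref{lem3} gives
\[
\|U\|^2=\sum_\pm\big(F_\pm,(d^*-d_{\gamma_\pm}^*)V\big)
\le\sum_\pm\|F_\pm\|\big(\|\iota_{\pm\beta-\theta}B^2V\|+o(1)\|V\|_\cD\big).
\]
By the parallelogram law and (\ref{basic}),
$\sum_\pm\|\iota_{\pm\beta-\theta}B^2V\|^2\le\kappa_0\|U\|^2$, and
$\|V\|_\cD\le C\|U\|$. The Cauchy--Schwarz inequality now proves (\ref{angle}).
We fix such an $R$.

With $F_+=0$, (\ref{angle}) shows that $\Pi A_\gamma:\ker\db\to\cK_\theta$ is
bounded below, uniformly for $\gamma$ on the segment from $\theta$ to $-\beta$
(with $R'$ fixed). These operators are norm continuous in $\gamma$, and the one
with $\gamma=\theta$ is onto. By the method of continuity, so is the one with
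$\gamma=-\beta$.

Given $f\in L^2_{(0,q)}(\Omega)$, let $F_+=A_\beta P_qf$. By what was just
shown, there is $g\in\ker\db$ such that $F_-=A_{-\beta}g$ satisfies
$\Pi(F_++F_-)=0$. From (\ref{dual}),
\[
(F_+,F_-)=(P_qf,g)=(f,g)=(A_\beta f,F_-).
\]
Expanding the left-hand side of (\ref{angle}), we find
\[
(1-\kappa_1)\big(\|F_+\|^2+\|F_-\|^2\big)\le-2\re(F_+,F_-)
\le2\|A_\beta f\|\,\|F_-\|.
\]
Therefore $\|A_\beta P_qf\|\le(1-\kappa_1)^{-1}\|A_\beta f\|$. As
$\beta=-s\omega_\rho$, this means that
\[
\|e^{s\Phi}P_qf\|\le C\|e^{s\Phi}f\|,
\]
with $C$ independent of $R'$.

Now let $f\in W^s_{(0,q)}(\Omega)$. Since $\phi(x)\le\log x$, the right-hand
side is at most $C\|f\|_s$. Since $\phi(x)\ge\log x-2\log R$ for $x\le R'$,
letting $R'\to\infty$ shows that $\Lambda^sP_qf$ is square integrable near
$b\Omega$. The form $u=P_qf$ satisfies $\db u=0$ and $\vartheta u=\vartheta f$,
where $\vartheta$ is the formal adjoint of $\db$. So $\Delta u$ is a combination
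of second derivatives of $f$, and is the restriction to $\Omega$ of a form in
$W^{s-2}(\C^n)$. For such $u\in L^2$, tangential regularity of order $s$ implies
full regularity of order $s$ near the boundary, which is noncharacteristic
([\ref{Ho}], Theorem~B.2.9). In the interior we use ellipticity. Thus $P_q$
preserves $W^s$, and it is continuous there by the closed graph theorem.

Finally, Boas and Straube ([\ref{BS}]) express $N_q$ as a sum of compositions of
$P_{q-1}$, $P_q$, $P_{q+1}$, multiplications by smooth forms, and the Neumann
and canonical solution operators for the weight $e^{-\tau|z|^2}$. For large
$\tau$ the latter are continuous in $W^s$ ([\ref{K1}], and interpolation). So
$N_q$ is continuous in $W^s$, and Theorem~\ref{thm2} is proved.
\bigskip
\goodbreak

\centerline{4. EXAMPLES}

Fix $c>0$. On $\C\setminus\{0\}$ we use the conformal coordinates $x=c\arg z$
(modulo $2\pi c$) and $y=c\log|z|$, and we write
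$\Delta=\partial_x^2+\partial_y^2$. The multivalued function $F=x-iy$ is
holomorphic. Let $D$ be a smooth relatively compact domain in this cylinder. Put
$\eta=Me^{-1/\dist(\cdot,D)}$ on $D'=\{\dist(\cdot,D)<d_0\}$, with $\eta=0$ on
$\ovl D$. For small $d_0$, $e^x\eta$ is strictly subharmonic on
$D'\setminus\ovl D$. For large $M$,
\[
\Omega_D=\{(z,w)\in D'\times\C:\ \rho:=|w|^2-2\re(we^{-iy})+\eta(z)<0\}
\]
is a smooth bounded domain. The worm domains of [\ref{DF1}] have the same form,
with $c=2$, $D=\{|y|<H\}$, and $\eta\ge0$ a smooth even convex function of $y$
that vanishes exactly on $\ovl D$. Their total winding is $2H$. For them too,
$e^x\eta$ is strictly subharmonic off $\ovl D$.

The identity
\[
e^x\rho=|we^{F/2}|^2-2\re(we^F)+e^x\eta
\]
shows that $\Omega_D$ is pseudoconvex. It also shows that a Levi null vector
lies over $\ovl D$ and is annihilated by $d(we^{F/2})$ and $d(we^F)$. So $\cN$
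consists of the unit multiples of $\partial/\partial z$ along
$\ovl D\times\{0\}$. There $\delta_{\bar z}=0$ and $\delta_{\bar w}=-e^{iy}/2$,
so that $\omega$ restricts to
\begin{equation}\label{leaf}
\omega=i\,\partial y=-\partial x .
\end{equation}

\begin{thm}\label{thm4}
The worm domain with total winding $2H$ is regular in $W^s$, $s\ge0$, if and
only if $s<\pi/(2H)$.
\end{thm}

Barrett proved that $P_0$ does not preserve $W^s$ when $s\ge\pi/(2H)$
([\ref{B1}]). If $s_0<\pi/(2H)$, take $\theta=\partial h$ with
$h=\log\cos(s_0y)$ near $\ovl D\times\{0\}$. Then
$\Theta_\theta-|\theta|^2=s_0^2|\omega|^2$ on $\cN$, by (\ref{leaf}), and
Theorem~\ref{thm2} applies. This proves Theorem~\ref{thm4}.

\begin{rem}
When $2H<\pi$, the worm has $DF=\pi/(\pi+2H)$ and $S=\pi/(\pi-2H)$
([\ref{L1}], [\ref{Y1}]). The bound in (\ref{range}) is then exactly
$\pi/(2H)$. So Theorem~\ref{thm3} is sharp on all these domains, and the
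endpoint in (\ref{range}) cannot be included.
\end{rem}

For Theorem~\ref{thm1}(b), we extend Barrett's argument to other bases $D$. The
scaling and the Fourier transform are taken from [\ref{B1}]. For the role of
Dirichlet problems in this context, see also [\ref{B2}] and [\ref{Ch}].

\begin{lem}\label{lem4}
Let $s_0>0$ not be an integer. Suppose that $u\in C^\infty(\ovl D)$ is real,
$u\not\equiv0$, $u=0$ on $bD$, and $\Delta(e^{s_0x}u)=0$. Then for $s>s_0$,
$P_0$ is not continuous on $W^s(\Omega_D)$.
\end{lem}

\begin{proof}
Assume that it is. Let $\Omega'=\{z\in D',\ \re(we^{-iy})>0\}$, and let
$\Omega^\infty$ be the part of $\Omega'$ over $D$. The dilates
$\Omega^\lambda=\{(z,\lambda w):(z,w)\in\Omega_D\}$ lie in $\Omega'$. As
$\lambda\to\infty$, they eventually contain any compact subset of
$\Omega^\infty$ and miss any compact set over $D'\setminus\ovl D$. Take
$f\in C_0^\infty(\Omega^\infty)$. A subsequence of its Bergman projections on
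the $\Omega^\lambda$, extended by zero, converges weakly in $L^2(\Omega')$ and
locally uniformly on $\Omega^\infty$. The limit $G$ belongs to the Bergman space
$A^2(\Omega^\infty)$, and
\begin{equation}\label{test}
(G,G')_{\Omega^\infty}=(f,G')\qquad\text{for all }G'\in A^2(\Omega').
\end{equation}
Fix an integer $k>s$. Holomorphic functions on $\Omega_D$ satisfy the standard
estimate $\||\rho|^{k-s}\partial_w^kg\|\le C\|g\|_s$. Apply it to the projection
of $f(z,\lambda w)$, whose $W^s$ norm is $O(\lambda^{s-1})$. Rescaling and
Fatou's lemma give
\begin{equation}\label{lim}
(\re\,we^{-iy})^{k-s}\,\partial_w^kG\in L^2(\Omega^\infty).
\end{equation}

Write $w=e^\zeta$, with $|\operatorname{Im}\zeta-y|<\pi/2$. By the Paley--Wiener
theorem,
\[
wG=\int_{\mathbb R}a(z,\tau)e^{i\tau\zeta}\,d\tau,\qquad
a(\cdot,\tau)\in A^2(D).
\]
We have $w^{k+1}\partial_w^kG=p(\partial_\zeta)(wG)$, where
$p(X)=(X-1)\cdots(X-k)$. Restrict this function to the lines $\zeta=\xi+iy$,
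$\xi\in\mathbb R$. By Cauchy's estimates and (\ref{lim}), the restriction and
its product with $e^{-s\xi}$ are both in $L^2(D\times\mathbb R)$. Hence
$p(i\tau)a(\cdot,\tau)$ is the boundary value, locally in $L^2$, of an
$L^2(D)$-valued holomorphic function on the strip $-s<\operatorname{Im}\tau<0$.
By uniqueness of boundary values, this function takes values in $A^2(D)$.

Let $h$ be a rational function with poles off $\ovl{D'}$. Use (\ref{test}) with
$wG'=h(z)\int\psi(\tau)e^{i\tau\zeta}d\tau$, for all
$\psi\in C_0^\infty(\mathbb R)$. For almost all real $\tau$, this gives
\[
2\pi\,\frac{\sinh\pi\tau}\tau\int_Da(z,\tau)\,\ovl{h(z)}\,e^{-2\tau y}
=\int_{\Omega^\infty}f\,\bar h\,e^{-(1+i\tau)\bar\zeta},
\]
with Euclidean measure in $z$ and $w$. After multiplication by $p(i\tau)$, the
identity continues into the strip. As $p(s_0)\ne0$, evaluation at $\tau=-is_0$
yields $a_0\in A^2(D)$, independent of $h$, with
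\begin{equation}\label{res}
\int_Da_0\,\ovl{he^{-2is_0y}}=\int_{\Omega^\infty}f\,\ovl{hw^{-1-s_0}} .
\end{equation}
Every component of the complement of $\ovl D$ meets the complement of
$\ovl{D'}$. By Mergelyan's theorem, (\ref{res}) therefore holds for all
holomorphic $h\in C^\infty(\ovl D)$. Take $h=e^{-s_0F}\partial_z(e^{s_0x}u)$.
This function is single valued, holomorphic, and not identically zero. Moreover,
$he^{-2is_0y}=\partial_z(e^{-is_0y}u)$ is orthogonal to $A^2(D)$, because $u=0$
on $bD$. So the right-hand side of (\ref{res}) vanishes for every $f$, a
contradiction.
\end{proof}

We now prove Theorem~\ref{thm1}(b). The base will be a thin cylinder with many
small holes, of the critical size familiar from homogenization ([\ref{CM}]).
Choose
\[
1/\sqrt{1-r}<s_1<m<s_2<s
\]
so that $[s_1,s_2]$ contains no integer, and choose $H$ with
$m^2+(\pi/2H)^2<s_2^2$. Let $l=2\pi c$ be small, with
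$H/l\in\frac12+\mathbb Z$. Denote by $\varrho$ the distance from $(x,y)$ to the
lattice $l\mathbb Z^2$, and put
\[
D=\{|y|<H,\ \varrho>\varrho_0\},\qquad\varrho_0=l\,e^{-2\pi/(ml)^2}.
\]
For each fixed real $\alpha$, there is an $l\mathbb Z^2$-periodic function
$g_\alpha$ such that off the lattice
\[
(\Delta+2\alpha\partial_x)g_\alpha=-m^2,\qquad
g_\alpha=1+\frac{m^2l^2}{2\pi}\log\frac\varrho l+O(l^2).
\]
Namely, $g_\alpha=1+m^2l^2\,\Gamma(\cdot/l)$, where $\Gamma$ has mean zero on
the unit torus and $(\Delta+2\alpha l\partial_x)\Gamma$ is the Dirac mass minus
$1$. The Fourier coefficients of $\Gamma$ differ from those for $\alpha=0$ by
$O(l|k|^{-3})$, $k\in\mathbb Z^2\setminus\{0\}$, and this is summable. In
particular,
\[
-Cl^2\le g_\alpha\le1+Cl^2\qquad\text{on }\ovl D .
\]

We first construct the neighborhoods. Choose $r<r_1<r_2<1$ with
$(r_2-r_1)m^2>1$, and let $f=r_1+(r_2-r_1)g_1$. For small $l$, we have on
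$\ovl D$
\[
r<f<1,\qquad e^{-x}\Delta(e^xf)=f-(r_2-r_1)m^2<0 .
\]
Extend $f$ from $\ovl D\times\{0\}$ to a smooth function on $\C^2$ with $r<f<1$,
and put $\rho_1=\delta/f$. By (\ref{leaf}),
$-\Theta_{\omega_{\rho_1}}-|\omega_{\rho_1}|^2=-\cL_{e^xf}/(e^xf)>0$ on $\cN$.
Consider the Levi form of the level sets of $\rho_1$ as a function on their unit
complex tangent vectors. It is nonnegative over $b\Omega_D$. By (\ref{exp}) with
$b=0$, its outward derivative is positive at each zero there. By compactness,
$\{\rho_1<\vp\}$ is pseudoconvex for all small $\vp$ (compare [\ref{Sa}]). These
domains satisfy (\ref{pinch}).

It remains to check the hypothesis of Lemma~\ref{lem4}. Let $\lambda(\alpha)$ be
the principal Dirichlet eigenvalue on $D$ of
$-e^{-\alpha x}\Delta e^{\alpha x}=-(\Delta+2\alpha\partial_x+\alpha^2)$. It is
continuous in $\alpha$ and has a positive eigenfunction. For $\alpha=s_1$ and
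small $l$, $g_{s_1}+2Cl^2$ is a positive strict supersolution. So
$\lambda(s_1)>0$.

Suppose that $\lambda(s_2)\ge0$, with eigenfunction $u>0$. Then
$v_1=e^{s_2x}u$ and $v_2(x,y)=v_1(-x,y)$ are superharmonic, and the fields
$b_i=\nabla\log v_i$ are single valued on $D$. They satisfy
$|b_i|^2\le-\operatorname{div}b_i$. For real $\psi\in C_0^\infty(D)$ we get,
integrating with respect to $dx\,dy$,
$\int|b_i|^2\psi^2\le2\int\psi\,\nabla\psi\cdot b_i$. Averaging and completing
the square, as in the supersolution construction of Hardy inequalities
([\ref{DFP}]), gives
\begin{equation}\label{hardy}
\int_D\Big|\frac{b_1-b_2}2\Big|^2\psi^2\le\int_D|\nabla\psi|^2 .
\end{equation}
By Fatou's lemma this extends to $\psi\in W^1_0(D)$. Take
\[
\psi=\cos\frac{\pi y}{2H}\cdot
\min\Big(1,\frac{\log(\varrho/\varrho_0)}{\log(l^2/\varrho_0)}\Big).
\]
Around each hole, the second factor has Dirichlet integral
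$2\pi/\log(l^2/\varrho_0)=(1+o(1))m^2l^2$ as $l\to0$. So the right-hand side of
(\ref{hardy}) equals $(m^2+(\pi/2H)^2+o(1))\,lH$. For $y$ outside a set of
measure $O(l)$, the circle at height $y$ lies in $D$ and $\psi=\cos(\pi y/2H)$
on it. On such a circle, the $x$-component of $(b_1-b_2)/2$ has mean $s_2$. So
the left-hand side of (\ref{hardy}) is at least $(s_2^2-o(1))\,lH$. For small
$l$, this contradicts the choice of $H$.

Thus $\lambda(s_2)<0$, and $\lambda(s_0)=0$ for some $s_0\in(s_1,s_2)$. By
Lemma~\ref{lem4}, $P_0$ is not continuous on $W^s(\Omega_D)$. The proof of
Theorem~\ref{thm1} is now complete.
\bigskip

\centerline{REFERENCES}

\begin{enumerate}
\item\label{A}
S.\ Agmon: \ Lectures on Exponential Decay of Solutions of Second-Order Elliptic
Equations, Math.\ Notes {\bf 29}, Princeton Univ.\ Press, 1982.

\item\label{B1}
D.E.\ Barrett: \ Behavior of the Bergman projection on the
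Diederich--Forn\ae ss worm, Acta Math. {\bf 168} (1992), 1--10.

\item\label{B2}
D.E.\ Barrett: \ The Bergman projection on sectorial domains, Contemp.\ Math.
{\bf 212} (1998), 1--24.

\item\label{BC}
B.\ Berndtsson and Ph.\ Charpentier: \ A Sobolev mapping property of the Bergman
kernel, Math.\ Z. {\bf 235} (2000), 1--10.

\item\label{BS}
H.P.\ Boas and E.J.\ Straube: \ Equivalence of regularity for the Bergman
projection and the $\db$-Neumann operator, Manuscripta Math. {\bf 67} (1990),
25--33.

\item\label{Ch}
M.\ Christ: \ Global $C^\infty$ irregularity of the $\db$-Neumann problem for
worm domains, J.\ Amer.\ Math.\ Soc. {\bf 9} (1996), 1171--1185.

\item\label{CM}
D.\ Cioranescu and F.\ Murat: \ A strange term coming from nowhere, Topics in
the Mathematical Modelling of Composite Materials, 45--93, Birkh\"auser, 1997.

\item\label{CIL}
M.G.\ Crandall, H.\ Ishii, and P.-L.\ Lions: \ User's guide to viscosity
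solutions of second order partial differential equations, Bull.\ Amer.\ Math.\
Soc. {\bf 27} (1992), 1--67.

\item\label{DFP}
B.\ Devyver, M.\ Fraas, and Y.\ Pinchover: \ Optimal Hardy weight for
second-order elliptic operator: an answer to a problem of Agmon, J.\ Funct.\
Anal. {\bf 266} (2014), 4422--4489.

\item\label{DF1}
K.\ Diederich and J.E.\ Forn\ae ss: \ Pseudoconvex domains: an example with
nontrivial Nebenh\"ulle, Math.\ Ann. {\bf 225} (1977), 275--292.

\item\label{DF2}
K.\ Diederich and J.E.\ Forn\ae ss: \ Pseudoconvex domains: bounded strictly
plurisubharmonic exhaustion functions, Invent.\ Math. {\bf 39} (1977), 129--141.

\item\label{Ha}
P.S.\ Harrington: \ Global regularity for the $\db$-Neumann operator and bounded
plurisubharmonic exhaustion functions, Adv.\ Math. {\bf 228} (2011), 2522--2551.

\item\label{Ho}
L.\ H\"ormander: \ The Analysis of Linear Partial Differential Operators III,
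Springer, 1985.

\item\label{K1}
J.J.\ Kohn: \ Global regularity for $\db$ on weakly pseudo-convex manifolds,
Trans.\ Amer.\ Math.\ Soc. {\bf 181} (1973), 273--292.

\item\label{K3}
J.J.\ Kohn: \ Quantitative estimates for global regularity, Analysis and
Geometry in Several Complex Variables, 97--128, Birkh\"auser, 1999.

\item\label{L1}
B.\ Liu: \ The Diederich--Forn\ae ss index I: for domains of non-trivial index,
Adv.\ Math. {\bf 353} (2019), 776--801.

\item\label{L2}
B.\ Liu: \ Pseudoconvexity of level sets, arXiv:2606.12672.

\item\label{LS}
B.\ Liu and E.J.\ Straube: \ Diederich--Forn\ae ss index and global regularity
in the $\db$-Neumann problem: domains with comparable Levi eigenvalues,
arXiv:2207.14197.

\item\label{PZ}
S.\ Pinton and G.\ Zampieri: \ The Diederich--Fornaess index and the global
regularity of the $\db$-Neumann problem, Math.\ Z. {\bf 276} (2014), 93--113.

\item\label{Sa}
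S.\ \c Sahuto\u glu: \ Strong Stein neighborhood bases, arXiv:0705.0507.

\item\label{S1}
E.J.\ Straube: \ Good Stein neighborhood bases and regularity of the
$\db$-Neumann problem, Illinois J.\ Math. {\bf 45} (2001), 865--871.

\item\label{S2}
E.J.\ Straube: \ Lectures on the $L^2$-Sobolev Theory of the $\db$-Neumann
Problem, European Math.\ Soc., 2010.

\item\label{Y1}
J.\ Yum: \ On the Steinness index, arXiv:1804.04304.

\item\label{Y2}
J.\ Yum: \ CR-invariance of the Steinness index, arXiv:1908.01214.
\end{enumerate}

\end{document}
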